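\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{hypo}[theo]{Hypothesis}
\def\rem{\medskip\noindent\textit{Remark: }}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\A{\mathbb A}\def\T{\mathbb T}
\def\MC{\mathcal M}\def\IC{\mathcal I}\def\LC{\mathcal L}\def\KC{\mathcal K}
\def\SC{\mathcal S}\def\EC{\mathcal E}\def\CC{\mathcal C}\def\DC{\mathcal D}\def\FC{\mathcal F}
\def\mf{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Integral cohomology and middle degree lattices]{The integral cohomology of a Shimura variety is determined by its middle degree lattices}
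\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a non-generic maximal ideal of the Hecke algebra, the $\Z_l$-cohomology of a Shimura variety can have torsion and occupy many degrees. For Shimura varieties of abelian type whose rational centre is discrete, we prove that all of it is determined by characteristic zero. It is the derived dual, over the completed group ring of the level, of the inverse limit of the torsion free lattices in middle degree. There is no condition on $l$, on the ramification or on the Hecke eigenvalues, and the variety need not be compact. We also prove that every symmetry of this system of lattices extends in exactly one way to the whole cohomology complex.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Boy}, P.~Boyer shows that the $\Z_l$-cohomology of a Kottwitz--Harris--Taylor variety, localized at a generic maximal ideal of the Hecke algebra, is free and concentrated in middle degree. Caraiani and Scholze \cite{CS1,CS2} prove such results for unitary groups of other signatures. After \cite{Ko2,HL}, Yang and Zhu \cite{YZ} have reached all Shimura varieties of abelian type. Genericity cannot be dropped, and the results on the remaining part of the cohomology are mainly of three kinds:
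\begin{itemize}
\item bounds on the degrees in which it occurs \cite{Boy,Ko1,CT};
\item explicit Hecke operators which kill it \cite{AHTW};
\item congruences between its Hecke eigenvalues and those of automorphic forms \cite{Sch2,Boy}.
\end{itemize}
The last kind says that torsion brings no new Satake parameters. It does not say what the torsion groups are, nor how the Galois group acts on them. The purpose of this paper is to show that characteristic zero determines these too.

Let $X_K$ be a Shimura variety of abelian type, of dimension $d$ and neat level $K=\prod_pK_p$, satisfying Hypothesis \ref{centre} on the centre. For $U\subset K$ open, let $L_U$ be the quotient of $H_d(X_U,\Z_l)$ by the kernel of the intersection form. This is a free $\Z_l$-module, a lattice in the dual of the interior cohomology $H^d_!(X_U,\Q_l)$. Put
$$\MC=\varprojlim_U L_U,\qquad \Lambda=\Z_l[[K]].$$
The limit is over all open subgroups, so the level becomes infinite at every prime. We prove the following statements, cf.\ Theorems \ref{main}, \ref{end} and \ref{lift}.

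\medskip
\noindent\textbf{Theorem A.} \textit{Let $A$ be a finitely generated $\Z_l$-module with a continuous action of $K$, and $V_A$ the associated local system. There is a canonical isomorphism
$$R\Gamma(X_K,V_A)\simeq \RHom_\Lambda(\MC,\Lambda)\otimes^{\mathbb L}_\Lambda A\,[-d],$$
where $\RHom$ is computed in the category of profinite $\Lambda$-modules.}

\medskip
\noindent\textbf{Theorem B.} \textit{The chain complex of the tower $(X_U)_U$ has no self-extensions of negative degree, and its endomorphism ring in the derived category is $\End_\Lambda(\MC)$. Every continuous $\Lambda$-linear action of a profinite group $\Gamma$ on $\MC$ comes from a unique lift of the cohomology complex of the tower to the derived category of $K\times\Gamma$-modules.}

\rem Taking for $A$ a permutation module, a lattice in an algebraic representation or a quotient of these, Theorem A gives all levels, weights and degrees, with the torsion and the classes coming from the boundary. By Theorem B the Galois action on these complexes is determined by its action on $\MC$.

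\medskip
It is essential to use infinitely many primes. For a compact Shimura curve, take instead the connected $l$-adic tower whose group is a small open subgroup of $SL_2(\Z_l)$. The duality spectral sequence of Calegari--Emerton \cite{CE} gives
$$0\to H^2(X_K,V_\Lambda)\to\Ext^1_\Lambda(\widetilde H_1,\Lambda)\to\Ext^3_\Lambda(\Z_l,\Lambda)\to0,$$
and the last term is non-zero, so the formula fails. We show that in the adelic tower the homology below the middle degree has infinite codimension: all its $\Ext$ groups with values in $\Lambda$ vanish. In fact any infinite set of suitable auxiliary primes is enough, together with $l$ if the variety is not compact. One can therefore keep a Hecke algebra, and we obtain the following consequences.
\begin{itemize}
\item The cohomology localized at a maximal ideal $\mf$ is free and concentrated in middle degree at all levels of the tower if and only if $\MC_\mf$ is projective, cf.\ Corollary \ref{proj}.
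\item Every cohomology group modulo $l^n$ is a Hecke and Galois equivariant subquotient of a sum of middle degree lattices, cf.\ Corollary \ref{subq}.
\item The plectic conjecture of Nekov\'a\v r--Scholl \cite{NS} asks for a lift of the cohomology complex to a group larger than the Galois group. For our varieties, Theorem B reduces it to the construction of an action on the module $\MC$. We do not construct that action here.
\end{itemize}

The proof has two steps. In \S\ref{s1} we show that, at pro-$p$ Iwahori level, a fixed polynomial in the diamond operators kills the cohomology below the middle degree, uniformly in $p$ and in the level away from $p$. As in \cite{Boy}, we use the affineness of a Newton stratum. The local input is the argument, familiar from Lusztig's work on monodromic sheaves \cite{Lus}, that a connected stabilizer acts trivially on a stalk. We apply it to a family closely related to the zips of \cite{PWZ}. Integral models at this level are studied in \cite{HR,PR}. The closest annihilation result is that of \cite{AHTW}, for $U(n,n)$ at hyperspecial level. Its operator is divisible by $p-1$, whereas we need $p\equiv1\bmod l$.

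In \S\ref{s2} we deduce that the trace map along one such prime kills the low degree cohomology, which gives the infinite codimension. These primes resemble those of Taylor--Wiles, but there is no condition on their Frobenius and no patching. The idea of playing codimension against the length of a complex comes from \cite{CG}. For non-compact varieties we also use the vanishing theorem of Scholze and Hansen--Johansson, recalled in \S\ref{s3}.

\tableofcontents

\section{Geometry of Shimura varieties at a split prime}\label{s1}

Throughout, $l$ is a prime and $(G,\DC)$ is a Shimura datum of abelian type, of dimension $d\geq1$ and reflex field $E$. We write $X_K$ for the Shimura variety of neat level $K$ over $\overline E\subset\mathbb C$, and $X_\infty=\varprojlim X_K$.

\begin{hypo}\label{centre}
The centre $Z_G$ is such that $Z_G(\Q)$ is discrete in $Z_G(\A_f)$.
\end{hypo}

This holds for data of Hodge type, for adjoint groups, and for unitary and special orthogonal groups. It makes $X_\infty\to X_K$ a $K$-torsor. Let $\widetilde G$ be the simply connected cover of $G^{\rm der}$. We fix a datum $(G_1,\DC_1)$ of Hodge type with a symplectic embedding, and an isogeny $G_1^{\rm der}\to G^{\rm der}$ identifying the adjoint data.

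\begin{nota}
Let $W$ be the absolute Weyl group, $Q^\vee$ the coroot lattice and $\lambda$ the sum of the positive coroots. Put
$$\delta=\prod_{w\neq w'\in W}\bigl([w\lambda-w'\lambda]-1\bigr)\in\Z[Q^\vee].$$
This element is $W$-invariant. As $\lambda$ is regular, it is non-zero in the domain $\F_l[Q^\vee]$.
\end{nota}

\begin{defi}
A prime $p$ is \emph{split} if it is prime to $2l$ and to the order of the centre of $\widetilde G$, if $G$ and $G_1$ have split reductive models over $\Z_p$ to which the isogeny extends, and if the symplectic embedding extends to a closed immersion for a self-dual $\Z_p$-lattice.
\end{defi}

We take these models from fixed models over a localization of $\Z$. Almost all primes which split completely in a suitable number field are split. For such a $p$, choose a split maximal torus and a Borel subgroup $T\subset B=TB_u$ over $\Z_p$, compatibly in all our groups, and let $I_p\subset\widetilde G(\Z_p)$ be the inverse image of $B_u(\F_p)$. Choose a generator $\zeta$ of the $l$-Sylow subgroup of $\F_p^\times$. Let $\delta_p\in\Z[\widetilde T(\F_p)]$ be the image of $\delta$ under $\nu\mapsto\nu(\zeta)$. It acts on the $I_p$-invariants of any representation of $G(\Z_p)$.

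\begin{theo}\label{kill}
There is an integer $c_0$, depending only on the Shimura data, such that $\delta_p^{c_0}$ kills $H^i(X_\infty,\Z/l^n)^{I_p}$ for all split $p$, all $n$ and all $i<d$.
\end{theo}

For the three lemmas which prepare the proof, we take $(G,\DC)=(G_1,\DC_1)$ and fix a split $p$. Sheaves have coefficients in $\Z/l^n$, we put $k=\overline\F_p$, and $\phi$ denotes Frobenius. Let $M$ be the dual of the symplectic representation. Let $\mu$ be a cocharacter of $T$ conjugate to the inverse of the Hodge cocharacter, so that $M=M_0\oplus M_1$ with $\mu$ of weight $i$ on $M_i$. The stabilizers $P^-$ of $M_0$ and $P^+$ of $M_1$ are opposite parabolic subgroups, with common Levi subgroup $G_\mu$.

Let $\EC$ be the dilatation of $G\times\A^1_k$ along $P^-\times\{0\}$. It is a smooth group scheme over $\A^1_k=\operatorname{Spec}k[t]$, with a homomorphism $\alpha$ to $G$. Since $\mu$ is minuscule, $\beta(e)=\mu(t)^{-1}\alpha(e)\mu(t)$ extends over $t=0$, as one sees on the big cell. At $t=0$ the image of $(\alpha,\beta)$ is $P^-\times_{G_\mu}P^+$.

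\begin{nota}
Let $Y=G\times G\times\A^1_k$, with special fibre $Y_0$ at $t=0$, and put
$$m:Y-Y_0\to G,\quad m(g_1,g_2,t)=g_1\mu(t)g_2,\qquad \Omega=\{(g_1,g_2)\in Y_0:\ g_2\phi(g_1)\in P^+P^-\}.$$
The map $h\mapsto h\phi(h)^{-1}$ is a $G(\F_p)$-torsor over $G$, the Lang torsor. Let $\LC_G$ be the direct image of the constant sheaf on its quotient by $B_u(\F_p)$. It is a local system on $G$ with an action of $T(\F_p)$.
\end{nota}

\begin{lemm}\label{local}
For $y\in Y_0(k)$ outside $\Omega$, the cohomology of the stalk $(R\Psi\, m^*\LC_G)_y$ is killed by $\delta_p^{c_1}$, where $c_1=2\dim G+1$.
\end{lemm}

\begin{proof}
Let $B'$ be the group of pairs $(b,s)\in B\times T$ such that $b$ projects to $s\phi(s)^{-1}=s^{1-p}$. Let $\KC$ be the direct image of the constant sheaf under $B'\to B\subset G$, with its action of the central subgroup $T(\F_p)\subset B'$.

The quotient of the Lang torsor by $B(\F_p)$ is $\{(g,hB)\in G\times G/B:\ h^{-1}g\phi(h)\in B\}$. Choose a local section $h$ of $G\to G/B$. The remaining $T(\F_p)$-torsor is then the pull-back of $B'\to B$ by $h^{-1}g\phi(h)$. By proper and smooth base change, the stalk at $y=(g_1,g_2)$ is thus the cohomology of a complex on $G/B$ whose stalks are
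$$(R\Psi\, m^*\KC)_{(h^{-1}g_1,\ g_2\phi(h))}.$$
These lie in degrees $0$ to $2\dim G$, and the points $(h^{-1}g_1,g_2\phi(h))$ are again outside $\Omega$. So it suffices to show that $\delta_p$ kills the cohomology sheaves of $R\Psi\, m^*\KC$ outside $\Omega$.

The smooth group scheme $B'\times\EC\times B'$ acts on $Y$ by
$$(g_1,g_2)\mapsto\bigl(b_1g_1\alpha(e)^{-1},\ \beta(e)g_2b_2^{-1}\bigr).$$
The sheaf $m^*\KC$ is equivariant, hence so are its nearby cycles. The central element $(s_1,1,s_2)$, with $s_i\in T(\F_p)$, acts as $s_1s_2^{-1}$.

Every orbit in $Y_0$ contains a pair $(n_1,n_2)$ of elements normalizing $T$. Indeed the Bruhat decomposition of $G$ brings us to $(n_1,gn_2)$ with $g\in G_\mu$. We then use the Bruhat decomposition of $G_\mu$ for its Borel subgroups $n_1^{-1}Bn_1\cap G_\mu$ and $n_2Bn_2^{-1}\cap G_\mu$. Let $w_i\in W$ be the class of $n_i$.

If $w_1w_2=1$, then on the whole orbit $g_2\phi(g_1)\in P^+\cdot w_1^{-1}Bw_1\cdot P^-$. A Borel subgroup containing $T$ is the product of its intersections with $P^+$ and $P^-$, so this orbit lies in $\Omega$.

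If $w=(w_1w_2)^{-1}\neq1$, embed $T$ in $B'$ by $s\mapsto(s^{1-p},s)$. The homomorphism
$$\mathbb G_m\to B'\times\EC\times B',\qquad z\mapsto\bigl(\lambda(z),\ (w_1^{-1}\lambda)(z)^{1-p},\ (w\lambda)(z)\bigr)$$
fixes $(n_1,n_2)$. Being connected, $\mathbb G_m$ acts trivially on the cohomology of the stalk at this point. Its element $\zeta$ acts as $(\lambda-w\lambda)(\zeta)\in T(\F_p)$. So one factor of $\delta_p$ kills this cohomology, and likewise at every point of the orbit.
\end{proof}

Let $K=G(\Z_p)K^p$ with $K^p$ small. Let $\SC$ be the smooth integral model of $X_K$ over $\breve\Z_p=W(k)$, which carries an abelian scheme \cite{Kis}. Let $J\subset G(\Z_p)$ be the inverse image of $B_u(\F_p)$, and let $\LC$ be the direct image of the constant sheaf under $X_{JK^p}\to X_K$.

\begin{theo}[cf.\ \cite{IKY}]\label{iky}
The $G(\Z_p)$-torsor on the generic fibre of the $p$-adic completion of $\SC$ is the \'etale realization of a prismatic $F$-crystal with $G$-structure of type $\mu$. Its value on $M$ is the prismatic Dieudonn\'e crystal of the abelian scheme.
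\end{theo}

Here ``of type $\mu$'' means that locally on a prism $(S,(\xi))$ the Frobenius lies in $G(S)\mu(\xi)G(S)$.

\begin{lemm}\label{transfer}
If the abelian variety at $x\in\SC(k)$ is not ordinary, then $\delta_p^{c_1}$ kills the cohomology of $(R\Psi\LC)_x$.
\end{lemm}

\begin{proof}
Write the completed local ring at $x$ as $R=\breve\Z_p[[u_1,\dots,u_d]]$. Consider the prism $(\mathfrak S,(t-p))$, where $\mathfrak S=R[[t]]$, $\phi(u_i)=u_i^p$ and $\phi(t)=t^p$. As $\mathfrak S$ is strictly henselian, the $G$-torsor given by Theorem \ref{iky} is trivial. Its Frobenius defines a point of the minuscule Schubert cell $G/P^-$ over $R$, which we lift to $g_1\in G(\mathfrak S)$. The Frobenius then has matrix $g_1\mu(t-p)g_2$ with $g_2\in G(\mathfrak S)$. Reducing modulo $p$ gives
$$\gamma=(g_1,g_2,t):\Spf k[[u,t]]\to Y.$$
Let $y$ be the image of the closed point.

We have $y\notin\Omega$. Indeed the Frobenius of $M\otimes k$ is $F=g_1\pi_0g_2\phi$, where $\pi_0$ is the projector on $M_0$. If $g_2\phi(g_1)\in P^+P^-$, then $\pi_0g_2\phi(g_1)\pi_0$ is invertible on $M_0$. So $F^2$ has the same rank as $F$, and $x$ is ordinary.

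Next, the map $\Spf k[[u]]\to P^+\backslash G$ given by $g_2(u,0)$ is formally \'etale. To see this, set $t=0$. By the crystalline comparison \cite{AL}, the Dieudonn\'e module over $R$ is $M\otimes R$, with Frobenius matrix $\Phi=\phi(g_1\mu(-p)g_2)$. The kernel of $\Phi$ modulo $p$ is the Frobenius pull-back of the Hodge filtration, so this filtration is $g_2^{-1}M_1$ modulo $p$. The connection matrix $\omega$ satisfies $d\Phi+\omega\Phi=\Phi\,\phi^*\omega$. Both $d\Phi$ and $\phi^*\omega$ vanish at $u=0$, hence so does $\omega$. The differential of our map is therefore the Kodaira--Spencer map at $x$. It is injective because $R$ is a quotient of the universal deformation ring of the $p$-divisible group \cite{Kis}, and both spaces have dimension $d$.

The group $G\times\EC$ acts on $Y$ by $(g_1,g_2)\mapsto(hg_1\alpha(e)^{-1},\beta(e)g_2\phi(h)^{-1})$, and $m^*\LC_G$ is equivariant. Since $d\phi=0$, the previous paragraph shows that the action map
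$$(G\times\EC)^\wedge_1\times_{k[[t]]}\Spf k[[u,t]]\to Y^\wedge_y$$
is surjective on tangent spaces. In suitable coordinates it is a projection, whose generic fibre has open polydiscs as fibres. Let $D^\flat$ be the open unit polydisc with coordinates $u_i$ over $\mathbb C_p^\flat$, where $t=p^\flat$. Open polydiscs are acyclic, and a stalk of nearby cycles is the cohomology of the tube \cite{Ber}. Hence
$$H^i(D^\flat,\gamma^*m^*\LC_G)\simeq H^i\bigl((R\Psi\, m^*\LC_G)_y\bigr).$$

In the same way, $(R\Psi\LC)_x$ is the cohomology of $\LC$ on the open unit polydisc $D$ over $\mathbb C_p$. The perfectoid space $\widetilde D=\varprojlim_{u\mapsto u^p}D$ has as tilt the perfection of $D^\flat$. On an affinoid perfectoid open $\operatorname{Spa}(S,S^+)$ of $\widetilde D$, we have the map of prisms $\mathfrak S\to W(S^{+\flat})$ given by $u_i\mapsto[u_i^\flat]$ and $t\mapsto[p^\flat]$. By the definition of the \'etale realization, the $G(\F_p)$-torsor on $\widetilde D$ tilts to the torsor of solutions of $(m\circ\gamma)\,\phi(h)=h$, which is the pull-back of the Lang torsor. Tilting and perfection preserve \'etale cohomology \cite{Sch1}, so
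$$H^i(\widetilde D,\LC)\simeq H^i(D^\flat,\gamma^*m^*\LC_G).$$
Finally $D$ is the quotient of $\widetilde D$ by the pro-$p$ group $\Z_p(1)^d$, so averaging makes $H^i(D,\LC)$ a direct summand of $H^i(\widetilde D,\LC)$. All these maps commute with $T(\F_p)$, and Lemma \ref{local} applies.
\end{proof}

Let $\SC_1$ be the normalization of $\SC$ in the Shimura variety of level $JK^p$. By \cite{MP} and \cite{LS1,LS2} it has toroidal and minimal compactifications $j:\SC_1\hookrightarrow\SC_1^{\rm tor}$ and $j^{\min}:\SC_1\hookrightarrow\SC_1^{\min}$, with a proper map $\SC_1^{\rm tor}\to\SC_1^{\min}$, such that:
\begin{itemize}
\item[(a)] a power of the Hasse invariant extends to a section of an ample line bundle on $\SC_{1,k}^{\min}$;
\item[(b)] \'etale locally on $\SC_1^{\rm tor}$, the map $j$ is the product of a torus embedding with a scheme $C$, and the zero set of the Hasse invariant comes from a closed subset of $C_k$ (the $p$-rank strata are well positioned);
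\item[(c)] the canonical map $H^i(X_{JK^p},\Z/l^n)\to H^i(\SC_{1,k},R\Psi\,\Z/l^n)$ is an isomorphism.
\end{itemize}

\begin{lemm}\label{lef}
Let $Z\subset\SC_k$ be the non-ordinary locus. For $i<d$, the canonical map $H^i(X_{JK^p},\Z/l^n)\to H^i(Z,R\Psi\LC)$ is injective.
\end{lemm}

\begin{proof}
Put $\FC=R\Psi\,\Z/l^n$ on $\SC_{1,k}$. Let $O\subset\SC_{1,k}^{\min}$ be the locus where the Hasse invariant is invertible, and let $Z^{\rm tor}\subset\SC_{1,k}^{\rm tor}$ be its zero set. We have an exact sequence
$$H^i_c(O,Rj^{\min}_*\FC)\to H^i(\SC_{1,k},\FC)\to H^i(Z^{\rm tor},Rj_*\FC).$$
In the charts (b), $\FC$ comes from $C_k$. By the K\"unneth formula, $Rj_*\FC$ commutes with restriction to $Z^{\rm tor}$. As $\SC_1\to\SC$ is finite, the last term is $H^i(Z,R\Psi\LC)$. The complex $\FC[d]$ is perverse, so $Rj_*^{\min}\FC[d]$ lies in perverse degrees $\geq0$. By (a) the scheme $O$ is affine, so the first term vanishes for $i<d$ by Artin's theorem \cite[4.1]{BBD}. We conclude by (c).
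\end{proof}

\begin{proof}[Proof of Theorem \ref{kill}]
Let $X_{1,\infty}$ be the tower for $G_1$. By Lemmas \ref{transfer} and \ref{lef}, and passing to the limit over $K^p$, the element $\delta_p^{c_1d}$ kills $H^i(X_{1,\infty}/J)$ for $i<d$.

We now use the description of connected components in \cite[2.1, 2.7]{Del}. The group $\widetilde G(\A_f)$ preserves the components of $X_{1,\infty}$ and of $X_\infty$. The stabilizer in $J$ of the neutral component $X_{1,\infty}^\circ$ is $J\cap G_1^{\rm der}(\Q_p)$, which is the image of $I_p$. So $X^\circ_{1,\infty}/I_p$ is a component of $X_{1,\infty}/J$, and its cohomology is a quotient of that of $X_{1,\infty}/J$.

The map $X_{1,\infty}^\circ\to X_\infty^\circ$ is a torsor under a profinite group which commutes with $\widetilde G(\A_f)$. Taking $I_p$-invariants is exact, so by the Hochschild--Serre spectral sequence $\delta_p^{c_0}$ kills $H^i(X_\infty^\circ)^{I_p}$ for $i<d$, where $c_0=c_1d^2$.

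Any other component is a translate of $X_\infty^\circ$ by some $g\in G(\A_f)$. Changing $g$ by an element of $\widetilde G(\Q_p)$, we may assume that $g_p$ normalizes $I_p$. It then acts on $\widetilde T(\F_p)$ through $W$ and fixes $\delta_p$, so the same conclusion holds for this component. Finally $H^i(X_\infty)$ embeds in the product of the $H^i$ of the components.
\end{proof}

\section{Negligible representations}\label{s2}

We return to a general $(G,\DC)$ and fix a neat level $K=\prod_pK_p$. Put $c=c_0d$. Choose $a$ such that $\delta^c$ has non-zero image in $\F_l[X_*(T^{\rm ad})/l^a]$; this is possible because $\delta^c\neq0$ in $\F_l[Q^\vee]$.

\begin{defi}
A prime $p$ is \emph{auxiliary} if it is split, $K_p=G(\Z_p)$ and $p\equiv1\bmod l^a$.
\end{defi}

By Chebotarev's theorem there are infinitely many auxiliary primes.

\begin{nota}
Fix a set $\Sigma$ of primes containing infinitely many auxiliary primes, and put
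$$K_\Sigma=\prod_{p\in\Sigma}K_p,\qquad K^\Sigma=\prod_{p\notin\Sigma}K_p,\qquad\Lambda=\Z_l[[K_\Sigma]].$$
A \emph{representation} of a profinite group is a discrete torsion $\Z_l$-module with a continuous action. Pontryagin duality exchanges representations of $K_\Sigma$ and profinite $\Lambda$-modules. The dual of $\Lambda$ is the injective representation $\IC=\CC(K_\Sigma,\Q_l/\Z_l)$ of locally constant functions.
\end{nota}

In the introduction, $\Sigma$ is the set of all primes.

\begin{defi}
A representation $N$ of $K_\Sigma$ is \emph{negligible} if $\delta_p^c$ kills $N^{I_p}$ for every auxiliary $p\in\Sigma$.
\end{defi}

This property passes to subquotients and to direct sums. For $p\in\Sigma$ auxiliary, let $H_p$ be the image of $\widetilde G(\Z_p)$ in $K_p$, a normal subgroup of $K_\Sigma$. Let $H_p^+$ be its pro-$p$ subgroup of elements congruent to $1$ modulo $p$, and let $\nu_p$ be the sum of the elements of $H_p/H_p^+$.

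\begin{lemm}\label{norm}
If $N$ is negligible and $lN=0$, then $\nu_p$ kills $N^{H_p^+}$.
\end{lemm}

\begin{proof}
Let $\Delta$ be the image in $T(\F_p)$ of the $l$-Sylow subgroup of $\widetilde T(\F_p)$. By the choice of $a$, we have $\delta_p^c\neq0$ in $\F_l[\Delta]$. Every non-zero ideal of this ring contains a non-zero $\Delta$-invariant element, hence the sum of the elements of $\Delta$. So this sum kills $N^{I_p}$. Now compute $\nu_p$ by summing first over $B_u(\F_p)$, which maps $N^{H_p^+}$ into $N^{I_p}$, then over $\Delta$, then over the cosets of $\Delta B_u(\F_p)$.
\end{proof}

\begin{prop}\label{orth}
If $N$ is negligible, then $\RHom_{K_\Sigma}(\IC,N)=0$. Equivalently, its Pontryagin dual satisfies $\Ext^i_\Lambda(N^\vee,\Lambda)=0$ for all $i$.
\end{prop}

\begin{proof}
The representation $\IC$ is the union of the $\IC[l^n]$, which are successive extensions of copies of $\IC[l]$. So it suffices to treat $\IC[l]$. We have
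$$\RHom_{K_\Sigma}(\IC[l],N)=\RHom_{\F_l[K_\Sigma]}\bigl(\IC[l],\RHom_{\Z_l}(\F_l,N)\bigr),$$
and the inner complex has the negligible cohomology groups $N[l]$ and $N/l$. We may therefore assume $lN=0$ and work over $\F_l$.

Write $\IC[l]=\bigcup_UA_U$ with $A_U=\CC(K_\Sigma/U,\F_l)$, where $U$ runs over the countably many open normal subgroups. It suffices to find, for each $U$, some $U'\subset U$ such that the restriction maps
$$H^i\bigl(K_\Sigma,\Hom(A_{U'},N)\bigr)\to H^i\bigl(K_\Sigma,\Hom(A_U,N)\bigr)$$
vanish for all $i$. Choose an auxiliary $p\in\Sigma$ with $K_p\subset U$, and let $U'$ be the kernel of $U\to G(\F_p)$. Then $A_{U'}$ is free over $\F_l[H_p/H_p^+]$. This has two consequences. First, $\Hom(A_{U'},N)$ is acyclic for $H_p$, so every class on the left is inflated from $H^i(K_\Sigma/H_p,\Hom_{H_p}(A_{U'},N))$. Second, $A_U\subset A_{U'}^{H_p}=\nu_pA_{U'}$.

An element of $\Hom_{H_p}(A_{U'},N)$ takes its values in $N^{H_p^+}$, so it vanishes on $A_U$ by Lemma \ref{norm}. The restriction map is thus induced by the zero map on coefficients.
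\end{proof}

\section{Recollections on completed cohomology after \cite{CE} and \cite{HJ}}\label{s3}

\begin{hypo}\label{sigma}
If $X_K$ is not compact, we assume $l\in\Sigma$. We fix a continuous action $\xi$ of $K_l$ on a free $\Z_l$-module of finite rank, and we take $\xi=\Z_l$ if $l\in\Sigma$.
\end{hypo}

For a compact variety we can thus keep the weight and the level at $l$ fixed. If $l\in\Sigma$, the weights are recovered as representations of $K_\Sigma$. For $U\subset K_\Sigma$ open we abbreviate $X_{UK^\Sigma}$ to $X_U$.

\begin{nota}
Put $\widetilde X=\varprojlim_UX_U$ and
$$\Pi(\xi)=R\Gamma(\widetilde X,V_\xi\otimes\Q_l/\Z_l)[d],$$
an object of the derived category of representations of $K_\Sigma$. Let $C(\xi)$ be its Pontryagin dual. It is the completed chain complex, shifted so that
$$H^i(C(\xi))=\varprojlim_UH_{d-i}(X_U,V_\xi^\vee).$$
\end{nota}

A finite triangulation of the Borel--Serre compactification represents $C(\xi)$ by a bounded complex of finite free $\Lambda$-modules. Dually, $\Pi(\xi)$ is a bounded complex of finite sums of copies of $\IC$. For a profinite $\Lambda$-module $A$, the same triangulation gives
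\begin{equation}\label{shapiro}
R\Gamma(X_K,V_\xi\otimes V_A)[d]=\Hom_\Lambda(C(\xi),A)=\Hom_\Lambda(C(\xi),\Lambda)\otimes_\Lambda A.
\end{equation}
For $A=\Lambda$, Poincar\'e duality identifies this with Borel--Moore homology:
\begin{equation}\label{pd}
\Ext^i_\Lambda(C(\xi),\Lambda)=\varprojlim_UH^{\rm BM}_{d-i}(X_U,V_\xi).
\end{equation}

\begin{theo}[cf.\ \cite{Sch2}, \cite{HJ}]\label{hj}
For any level away from $l$, the completed cohomology groups $\widetilde H^i_c$ and $\widetilde H^i$ of the $l$-adic tower, with coefficients in $\Z_l$, vanish for $i>d$. Moreover $\widetilde H^d_c\to\widetilde H^d$ is surjective.
\end{theo}

\rem In \cite{HJ} the centre is required to satisfy the Leopoldt conjecture. This is automatic under Hypothesis \ref{centre}, since its arithmetic subgroups are finite.

\begin{prop}\label{shape}
\textup{(i)} $H^i(\Pi(\xi))$ is negligible for $i<0$.

\textup{(ii)} $H^i(\Pi(\xi))=0$ for $i>0$.

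\textup{(iii)} The map $\varprojlim H_d(X_U,V_\xi^\vee)\to\varprojlim H_d^{\rm BM}(X_U,V_\xi^\vee)$ is injective.
\end{prop}

\begin{proof}
Point (i) follows from Theorem \ref{kill} and the spectral sequence
$$H^r\bigl(K^\Sigma,H^s(X_\infty,\Q_l/\Z_l)^{I_p}\otimes\xi\bigr)\Rightarrow H^{r+s}(\widetilde X,V_\xi\otimes\Q_l/\Z_l)^{I_p},$$
which has at most $d$ terms in each total degree $<d$.

Suppose $X_K$ compact. Then (iii) is clear. By (\ref{pd}), the dual of $H^i(\Pi(\xi))$ is $\Ext^{-i}_{K_\Sigma}(\IC,\Pi(\xi^\vee))$. By (i) and Proposition \ref{orth}, we may replace $\Pi(\xi^\vee)$ here by $\tau_{\geq0}\Pi(\xi^\vee)$, so this group vanishes for $i>0$.

Otherwise $l\in\Sigma$. Theorem \ref{hj} says that the completed cohomology vanishes in degrees $>d$, and that of the Borel--Serre boundary in degrees $\geq d$. By universal coefficients the same holds for $\Z/l^n$, hence for $\Q_l/\Z_l$. Passing to the limit over the level at $\Sigma-\{l\}$ gives (ii) and the statement dual to (iii).
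\end{proof}

\section{Reconstruction of the cohomology}\label{s4}

\begin{nota}
Let $L_U(\xi)$ be the quotient of $H_d(X_U,V_\xi^\vee)$ by the kernel of its intersection pairing with $H_d(X_U,V_\xi)$. It is free over $\Z_l$, and its dual $L_U(\xi)^*$ is a lattice in $H^d_!(X_U,V_\xi\otimes\Q_l)$. Put
$$\MC(\xi)=\varprojlim_UL_U(\xi).$$
Homomorphisms of profinite modules are always continuous.
\end{nota}

\begin{theo}\label{main}
The natural map $H^0(C(\xi))\to\MC(\xi)$ is an isomorphism. The resulting map $\MC(\xi)\to C(\xi)$ induces an isomorphism
$$R\Gamma(X_K,V_\xi\otimes V_\Lambda)[d]\xrightarrow{\ \sim\ }\RHom_\Lambda(\MC(\xi),\Lambda)$$
in the derived category of right $\Lambda$-modules. Hence, for every profinite $\Lambda$-module $A$,
$$R\Gamma(X_K,V_\xi\otimes V_A)\simeq\RHom_\Lambda(\MC(\xi),\Lambda)\otimes_\Lambda^{\mathbb L}A\,[-d].$$
\end{theo}

\begin{proof}
By Proposition \ref{shape} (ii) we have a triangle $H^0(C(\xi))\to C(\xi)\to\tau_{>0}C(\xi)$. By Propositions \ref{shape} (i) and \ref{orth}, $\RHom_\Lambda(\tau_{>0}C(\xi),\Lambda)=0$. Therefore
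\begin{equation}\label{deg}
\Hom_\Lambda(C(\xi),\Lambda)\xrightarrow{\ \sim\ }\RHom_\Lambda(H^0(C(\xi)),\Lambda).
\end{equation}
In view of (\ref{shapiro}), it remains to prove the first assertion. Surjectivity holds because inverse limits of compact modules are exact.

Let $x=(x_U)$ be in the kernel. By (\ref{pd}) and (\ref{deg}) for $\xi^\vee$, the image of $x$ in $\varprojlim H_d^{\rm BM}(X_U,V_\xi^\vee)$ is determined by the homomorphism $H^0(C(\xi^\vee))\to\Lambda$ which it defines. For $U$ normal, the projection of this homomorphism to $\Z_l[K_\Sigma/U]$ is
$$y\mapsto\sum_{g\in K_\Sigma/U}\langle x_U,g^{-1}y_U\rangle\,g,$$
where $\langle\ ,\ \rangle$ is the intersection pairing. This is zero by assumption. So $x$ has zero image in Borel--Moore homology, and $x=0$ by Proposition \ref{shape} (iii).
\end{proof}

\rem Dualizing once more, $C(\xi)$ is the derived bidual of $\MC(\xi)$. This gives homology and compactly supported cohomology. By (\ref{pd}) we also get
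$$\varprojlim_UH^{\rm BM}_{d-i}(X_U,V_\xi)\simeq\Ext^i_\Lambda(\MC(\xi),\Lambda),$$
that is, the spectral sequence of \cite{CE} degenerates in this tower.

\medskip
From now on we drop $\xi$ from the notation.

\begin{theo}\label{end}
Let $C'$ and $\MC'$ be attached to a second set of data as above, possibly for another Shimura variety, with the same group $K_\Sigma$. Then
$$\Ext^i_\Lambda(C',C)=0\ \text{ for } i<0,\qquad\Ext^0_\Lambda(C',C)=\Hom_\Lambda(\MC',\MC).$$
\end{theo}

\begin{proof}
As $\Pi$ is a bounded complex of sums of copies of $\IC$, Proposition \ref{orth} gives $\RHom(\Pi,\tau_{<0}\Pi')=0$. Both complexes lie in degrees $\leq0$. Hence $\RHom(\Pi,\Pi')=\RHom(\Pi,H^0(\Pi'))$, which vanishes in negative degrees and equals $\Hom(H^0(\Pi),H^0(\Pi'))$ in degree $0$. Now dualize and apply Theorem \ref{main}.
\end{proof}

\rem An isomorphism $\MC'\simeq\MC$ thus extends uniquely to the complexes. For $C'=C$, the differential graded algebra $\tau_{\leq0}\RHom_\Lambda(C,C)$ is quasi-isomorphic to the torsion free ring $\End_\Lambda(\MC)$. So every $R\Gamma(X_K,V_\xi\otimes V_A)$ is canonically a complex of modules over this ring. In particular, a relation between Hecke operators and Galois elements which holds on the lattices $L_U$ holds on all these complexes, with no nilpotent error.

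\begin{theo}\label{lift}
Let a profinite group $\Gamma$ act continuously and $\Lambda$-linearly on $\MC$. Then $\Pi$ lifts to an object of the bounded below derived category of representations of $K_\Sigma\times\Gamma$ which induces the given action on $H^0(\Pi)=\MC^\vee$. This lift, with its identification with $\Pi$, is unique up to unique isomorphism.
\end{theo}

\begin{proof}
Let $\mathbf D$ and $\mathbf D_\Gamma$ be the derived $\infty$-categories of representations of $K_\Sigma$ and of $K_\Sigma\times\Gamma$, restricted to objects in degrees $\geq-d$. The forgetful functor $\mathbf D_\Gamma\to\mathbf D$ is conservative, and has the exact right adjoint $\CC(\Gamma,-)$. It commutes with totalizations of cosimplicial objects, since each cohomology group of a totalization is computed by a finite partial totalization. By the Barr--Beck theorem \cite[4.7.3.5]{Lur}, $\mathbf D_\Gamma$ is the category of coalgebras for the comonad $\CC(\Gamma,\Z)\otimes-$ on $\mathbf D$.

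The abelian group $\CC(\Gamma,\Z)$ is free, by N\"obeling's theorem. So the comonad preserves the full subcategory $\mathbf S$ of direct sums of copies of $\Pi$, and also the full subcategory $\mathbf S_0$ of direct sums of copies of $H^0(\Pi)$.

Direct sums of negligible representations are negligible. The proof of Theorem \ref{end} therefore shows that the mapping spaces of $\mathbf S$ are discrete and that $H^0:\mathbf S\to\mathbf S_0$ is an equivalence. Truncation commutes with the forgetful functor and with its right adjoint, so this equivalence identifies the two comonads. Coalgebra structures on $\Pi$ thus correspond to coalgebra structures on $H^0(\Pi)$, and these are the continuous actions of $\Gamma$ commuting with $K_\Sigma$.
\end{proof}

\rem For $A$ finite we have $R\Gamma(X_K,V_\xi\otimes V_A)[d]=\RHom_{K_\Sigma}(A^\vee,\Pi)$. So all these complexes lift to the derived category of $\Gamma$, functorially in $A$. For $\Gamma=\operatorname{Gal}(\overline E/E)$, uniqueness shows that we recover \'etale cohomology. It also shows that the \'etale complexes are inflated from the image of the Galois group in $\operatorname{Aut}(\MC)$.

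\medskip
Since $C$ is a bounded complex of finite free modules, the ring $\Ext^0_\Lambda(C,C)$ is profinite and acts continuously on homology and cohomology at each finite level. Let $\T$ be a commutative $\Z_l$-algebra of Hecke operators at primes outside $\Sigma\cup\{l\}$. The closure of its image in this ring is a product of local rings. A maximal ideal $\mf$ of $\T$ containing $l$ thus defines direct summands $C_\mf$ and $\MC_\mf$, which may be zero.

\begin{coro}\label{proj}
\textup{(i)} The following are equivalent: $\MC_\mf$ is a projective profinite $\Lambda$-module; for all $U$, the cohomology $H^*(X_U,V_\xi)_\mf$ is free and concentrated in degree $d$.

\textup{(ii)} If $C_\mf\neq0$, the largest $j$ such that $H^{d+j}(X_U,V_\xi/l)_\mf\neq0$ for some $U$ is the largest $j$ such that $\Ext^j_\Lambda(\MC_\mf,\Lambda)\neq0$.
\end{coro}

\begin{proof}
(i) Put $N=\tau_{>0}C_\mf$. If $\MC_\mf$ is projective, it is a summand of a product of copies of $\Lambda$, so $\RHom(N,\MC_\mf)=0$. Then $N$ is a summand of $C_\mf$. As $\RHom(N,C_\mf)=0$, we get $N=0$. So $C_\mf$ is a projective module in degree $0$, and (\ref{shapiro}) gives the second condition.

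Conversely, suppose the second condition holds. For $U$ normal, $\F_l[K_\Sigma/U]\otimes_\Lambda C_\mf$ is a perfect complex with cohomology only in degree $0$. This cohomology is projective, since the group algebra is self-injective. So $\RHom(C_\mf,A)$ is concentrated in degree $0$ for every finite $A$, which means that $C_\mf$ is a projective module in degree $0$.

(ii) The top cohomology group of the perfect complex $\RHom_\Lambda(\MC_\mf,\Lambda)$ commutes with $\otimes_\Lambda\F_l[K_\Sigma/U]$. Being profinite and non-zero, it remains non-zero after this tensor product for some $U$.
\end{proof}

\begin{coro}\label{subq}
For all $i$, $n$ and $U$, there is an open $U'\subset K_\Sigma$ such that $H^i(X_U,V_\xi/l^n)$ is a subquotient of a finite sum of copies of the lattice $L_{U'}^*\subset H^d_!(X_{U'},V_\xi\otimes\Q_l)$. This holds equivariantly for $\operatorname{Gal}(\overline E/E)$ and for all Hecke operators outside $\Sigma\cup\{l\}$.
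\end{coro}

\begin{proof}
Let $\mathcal B$ be the closed subring of $\End(\Pi)$ generated by these operators, and let $\mathfrak a_{U'}$ be the annihilator of $L_{U'}^*$ in $\mathcal B$. These closed ideals decrease with $U'$, and their intersection is zero by Theorem \ref{end}. By compactness, one of them lies in the annihilator of the finite module $H^i(X_U,V_\xi/l^n)$, which is open. This module is then a quotient of a finite free $\mathcal B/\mathfrak a_{U'}$-module. Finally $\mathcal B/\mathfrak a_{U'}$ embeds in $\End_{\Z_l}(L_{U'}^*)$, which is a finite sum of copies of $L_{U'}^*$ as a left module.
\end{proof}

\rem For a compact variety, such as those of Kottwitz--Harris--Taylor, $\Sigma$ can be any infinite set of auxiliary primes. The lattice then has the same weight as the torsion class, and the same level at $l$ and at all ramified primes.

\begin{thebibliography}{99}

\bibitem{AHTW} L.~A'Campo, B.~Hevesi, J.~A.~Thorne and D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

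\bibitem{AL} J.~Ansch\"utz and A.-C.~Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi 11 (2023).

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Ber} V.~Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. 125 (1996).

\bibitem{Boy} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz-Harris-Taylor}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{CE} F.~Calegari and M.~Emerton, \emph{Completed cohomology: a survey}, in Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

\bibitem{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{CS1} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

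\bibitem{CS2} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem{CT} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, arXiv:2107.10081.

\bibitem{Del} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem{HR} T.~Haines and M.~Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties}, arXiv:2309.08705.

\bibitem{HJ} D.~Hansen and C.~Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, arXiv:2011.03951.

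\bibitem{IKY} N.~Imai, H.~Kato and A.~Youcis, \emph{The prismatic realization functor for Shimura varieties of abelian type}, arXiv:2310.08472.

\bibitem{Kis} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{Ko1} T.~Koshikawa, \emph{Vanishing theorems for the mod $p$ cohomology of some simple Shimura varieties}, arXiv:1910.03147.

\bibitem{Ko2} T.~Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem{LS1} K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018); \emph{II}, Springer Proc. Math. Stat. 245 (2018).

\bibitem{LS2} K.-W.~Lan and B.~Stroh, \emph{Compactifications of subschemes of integral models of Shimura varieties}, Forum Math. Sigma 6 (2018).

\bibitem{Lur} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{Lus} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, 1984.

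\bibitem{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{NS} J.~Nekov\'a\v r and A.~J.~Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).

\bibitem{PR} G.~Pappas and M.~Rapoport, \emph{Toric schemes and integral models for Shimura varieties with $\Gamma_1(p)$-type level}, arXiv:2602.23245.

\bibitem{PWZ} R.~Pink, T.~Wedhorn and P.~Ziegler, \emph{Algebraic zip data}, Doc. Math. 16 (2011).

\bibitem{Sch1} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem{Sch2} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.

\end{thebibliography}

\end{document}
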